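\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\uu}{{\sf u}}
\newcommand{\KK}{{\sf K}}
\newcommand{\sm}{\smallsetminus}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\title{Small holomorphic disks and thin aspherical bands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove size inequalities for aspherical manifolds in all dimensions by a Borsuk--Ulam argument on spaces of loops, suggested by the linear model for holomorphic disks in symplectic quotients. A band with aspherical, or just rationally essential, cross-section has width at most $\pi/(n-1)$ in a closed $n$-manifold of sectional curvature at least one, at most $\pi/n$ in the unit ball of any $n$-dimensional normed space, and at most $2/n$ in the unit ball of $\ell^\infty_n$. The last bound is attained whenever $n$ is a power of two. A closed aspherical manifold immersed with codimension $c$ in the unit ball of ${\mb R}^n$ has normal curvature greater than $n/(\pi c)$ somewhere. A rationally essential Lagrangian with spin universal cover in the unit ball of ${\mb C}^n$ bounds a nonconstant holomorphic disk of area at most $\pi/n$, and there are sharp versions for ellipsoids and toric quotients. No virtual cycles, minimal hypersurfaces or Dirac operators are used.
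\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we use the rotation of loops to bound the size of aspherical manifolds in symplectic and Riemannian geometry. The argument begins with a compactness question for disks with Lagrangian boundary condition in a vector space, and its main consequences are metric inequalities of a kind usually obtained from scalar curvature. We first recall the two settings and how they are related, and then state the results.

\subsection{Holomorphic disks in symplectic quotients}

Let $\bar X=\mu^{-1}(0)/G$ be a symplectic quotient of a complex vector space $X$. A Lagrangian $\bar L\subset\bar X$ lifts to a $G$-invariant Lagrangian $L\subset X$, and holomorphic disks in $(X,L)$ are called quasidisks. Woodward \cite{Woodward} built a Floer theory from them. Its comparison with the Floer theory of $\bar L$, through the adiabatic limit of disk vortices, was begun by Wang--Xu \cite{WX} and continued by Woodward--Xu \cite{WoX}. The attraction of this approach, as of Givental's linear model for closed curves \cite{Givental}, is that upstairs a curve is just a Fourier series.

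A basic quantitative question is how small the smallest disk must be. For a closed Lagrangian $L\subset{\mb C}^n$ let $\hbar(L)$ be the least area of a nonconstant holomorphic disk with boundary on $L$. Gromov's argument \cite{Gromov85} produces one bubble, and gives $\hbar(L)\le\pi$ when $L$ lies in the unit ball. For tori, Cieliebak--Mohnke \cite{CM} found disks of area at most $\pi/n$, by stretching the neck of curves with a tangency condition. They conjectured the corresponding bound for ellipsoids. This was later obtained with virtual techniques, see Pereira \cite{Pereira} and Faisal--Li \cite{FL}. The second work builds on the string topology of Fukaya \cite{Fukaya} and Irie \cite{Irie20}, which applies to aspherical Lagrangians.

\subsection{Bands and normal curvature}

The same factor $1/n$ appears in Riemannian geometry. Gromov \cite{Gromov18} proved that if $T^{n-1}\times[0,1]$ has scalar curvature at least $n(n-1)$, then its two boundary components are at distance at most $2\pi/n$. He deduced that a hypersurface $T^{n-1}$ in the unit ball or sphere has a principal curvature of order at least $n$. He has asked for a proof of this Euclidean fact which avoids scalar curvature, and has proposed a bound of order $n/c$ in codimension $c$; see \cite{Gromov18, GromovFour, Gromov22}. In very large codimension the optimal bound for tori was found by Petrunin \cite{Petrunin}.

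The known proofs use minimal hypersurfaces or Dirac operators (see also \cite{CZ}), and need an obstruction to positive scalar curvature as input. For general aspherical cross-sections this input is a form of the aspherical conjecture (cf.\ \cite{CL}). Even with it, scalar curvature cannot improve the constant $2\pi/n$, and it does not apply to general norms. Under the stronger assumption $\sec\ge1$, the optimal width $\pi/2$ of torical bands in dimension three is due to Zhu \cite{Zhu}; see also Ge \cite{Ge}.

The two subjects are linked as follows. Let $g$ be a smooth distance function on a band of width $w$ with cross-section $\Sigma$. For an embedded circle $C\subset(-\frac w2,\frac w2)\times(-1,1)$, the set
\[
\{(x,t\,dg_x)\ |\ (g(x),t)\in C\}
\]
is a Lagrangian $\Sigma\times S^1$ in the unit codisk bundle. Its periods are the multiples of the area enclosed by $C$, which can be close to $2w$. So a bound on the area of disks should have a counterpart for widths. We use this only as a guide.

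\subsection{Main results of this paper}

\begin{defn}\label{defn11}
A class $\alpha\in H^*(Y;{\mb Q})$ is {\bf aspherical} if it is pulled back by a map $Y\to B\Gamma$ for some discrete group $\Gamma$.
\begin{enumerate}
\item A closed connected oriented manifold $L$ is {\bf essential} if $\int_L\alpha\ne0$ for some aspherical class $\alpha$.

\item Let $M$ be a Riemannian manifold or a normed space, of dimension $n$. A {\bf band of width $w$} in $M$ is an oriented open subset $V$ with a proper, locally $1$-Lipschitz map $g:V\to(-\frac w2,\frac w2)$. Let $\tau$ generate $H^1({\mb R},{\mb R}\sm0)$, so that $g^*\tau$ has compact support. The band is {\bf essential} if $\int_V\alpha\cup g^*\tau\ne0$ for some aspherical $\alpha\in H^{n-1}(V;{\mb Q})$.
\end{enumerate}
\end{defn}

Closed oriented aspherical manifolds are essential, and so is every manifold which maps to one with nonzero degree. Suppose $\Sigma^{n-1}$ is essential and $\Sigma\times[0,1]\subset M$ has its boundary components at intrinsic distance $w$. Then $g={\rm dist}(\cdot,\Sigma\times0)-\frac w2$, restricted to $\{|g|<\frac w2\}$, defines an essential band of width $w$.

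\begin{thm}\label{thmband}
Let $(V,g)$ be an essential band of width $w$ in $M^n$.
\begin{enumerate}
\item If $M$ is closed, $n\ge2$ and $\sec\ge1$, then $w\le\pi/(n-1)$.
\item If $M$ is a normed space and $V$ is bounded, then $w\le\frac{\pi}{2n}\,{\rm diam}\,V$. In particular $w\le\pi/n$ if $V$ lies in the unit ball.
\item If $M=\ell^\infty_n$ and $V\subset[-1,1]^n$, then $w\le2/n$.
\end{enumerate}
The bound in (1) is attained for $n=2,3$. The bound in (3) is attained whenever $n$ is a power of two.
\end{thm}

For example, an aspherical hypersurface of the unit sphere $S^n$ has normal injectivity radius at most $\pi/(2n-2)$. For $n\ge4$ this improves on the scalar curvature bound even for tori, by a factor tending to two. The next theorem allows immersions and any codimension.

\begin{thm}\label{thmcurv}
Let a closed aspherical manifold $\Sigma$ of positive dimension be immersed with codimension $c\ge1$ in the Euclidean unit ball of ${\mb R}^n$. Let $\kappa$ be the maximum of $|{\rm II}(v,v)|$ over unit tangent vectors. Then for every odd prime $p$ with $c(p-1)<2n$,
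\[
\kappa\ \ge\ \frac1{2\sin(\pi/2p)}\ >\ \frac p\pi .
\]
In particular $\kappa>\frac n{\pi c}$, and $\kappa\ge\big(\frac2\pi-o(1)\big)\frac nc$ as $n/c\to\infty$.
\end{thm}

On the symplectic side we prove the following.

\begin{thm}\label{thmdisk}
Let $L\subset{\mb C}^n$ be an essential Lagrangian whose universal cover is spin. Then for all $t_1,\dots,t_n\ge0$ with $\sum t_j=1$,
\[
\hbar(L)\ \le\ \max_{z\in L}\ \sum_{j=1}^n t_j\,\pi|z_j|^2 .
\]
\end{thm}

If $L$ lies in the ellipsoid $\{\sum\pi|z_j|^2/a_j\le1\}$, this gives $\hbar(L)\le(\sum1/a_j)^{-1}$, with equality for the monotone product torus in its boundary.

Now let $\bar X=\mu^{-1}(0)/G$ be a compact toric manifold, presented by Delzant's construction. Let $P=\{\ell_j\ge0\}$ be its polytope, normalized so that $\ell_j$ pulls back to $\pi|z_j|^2$ on $\mu^{-1}(0)$. Put $T(P)=\max_{x\in P}\min_j\ell_j(x)$.

\begin{cor}\label{cortoric}
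Every closed orientable aspherical Lagrangian $\bar L\subset\bar X$ bounds a nonconstant quasidisk of area at most $T(P)$. Hence some class in $\pi_2(\bar X,\bar L)$ has area in $(0,T(P)]$. The bound for quasidisks is attained by a toric fiber.
\end{cor}

For aspherical Lagrangians in ellipsoids, the area bound belongs to the works cited above. What Theorem \ref{thmdisk} adds is the class of essential Lagrangians, and a proof which needs only compactness modulo bubbling. To our knowledge Theorems \ref{thmband} and \ref{thmcurv} are new, apart from the low-dimensional cases and the bounds of order $n$ recalled above. We prove nothing under a scalar curvature assumption alone, and we do not address the conjecture on the open quantum Kirwan map in \cite{WX}. We also do not claim that the order $n/c$ is optimal for the Euclidean norm.

All the proofs follow one pattern. An aspherical class extends, equivariantly for rotation, from constant loops to contractible loops. This forces certain equivariant equations on loops to have a noncompact space of solutions, as in the Borsuk--Ulam theorem. We choose equations saying that a range of Fourier coefficients vanishes. For disks, they prevent bubbling unless it happens at many points at once. For bands, they prevent a slow loop from reaching the boundary.

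Several ingredients have well-known precedents. Euler classes for loop rotation underlie the capacities of Ekeland--Hofer \cite{EH} and Gutt--Hutchings \cite{GH}. Goodwillie's theorem \cite{Goodwillie} was brought into symplectic topology by Viterbo \cite{Viterbo}. Discarding the loops which leave a domain is modelled on Irie \cite{Irie14}. Breaking a curve into many pieces to find a small one is the idea of \cite{CM}, and of the bend-and-break theorem of Jovanovic--Lehmann--Riedl \cite{JLR}. Section \ref{sec5} uses the standard ${\mb Z}/p$ Borsuk--Ulam method (cf.\ \cite{Matousek}).

\subsection{Organization of this paper}

Section \ref{sec2} sets up the equivariant classes. In Section \ref{sec3} we prove Theorem \ref{thmdisk} and Corollary \ref{cortoric}. Section \ref{sec4} contains the proof of Theorem \ref{thmband}, and Section \ref{sec5} that of Theorem \ref{thmcurv}. These three sections are independent of one another. Appendix \ref{appa} collects the classical results that we quote.

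\section{Equivariant Classes on Spaces of Loops}\label{sec2}

\subsection{Conventions}

\subsubsection*{The groups}
Let $\KK$ be either $S^1={\mb R}/2\pi{\mb Z}$ or its subgroup ${\mb Z}/p$, with $p$ an odd prime. Cohomology has coefficients in ${\mb Q}$ in the first case and in ${\mb F}_p$ in the second. We write $H^*_\KK$ for Borel cohomology, ${\mb C}_k$ for the representation of weight $k$, and $\uu\in H^2_\KK({\rm pt})$ for the Euler class of ${\mb C}_1$. All powers of $\uu$ are nonzero. For a $\KK$-manifold $Y$ we put
\[
H^*_{\KK,c}(Y)=\varinjlim H^*_\KK(Y,Y\sm C),
\]
where $C$ runs over compact invariant subsets.

\subsubsection*{The loops}
Let ${\mc L}Y$ be the space of continuous loops in a manifold $Y$, and ${\mc L}_0Y$ the subspace of contractible ones. The circle acts by $(s\cdot\gamma)(t)=\gamma(t+s)$, with fixed set $Y$. For a loop in a vector space, the Fourier coefficient
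\[
\hat\gamma(k)=\frac1{2\pi}\int_0^{2\pi}\gamma(t)e^{-ikt}dt
\]
has weight $k$.

\subsubsection*{The class of an equation}
Let $U$ be an invariant open subset of a $\KK$-space $Y$. Let $\Phi:U\to R$ be a continuous equivariant map to an oriented representation, whose zero set $Z$ is closed in $Y$. Pulling back the Thom class and using excision, we get
\[
[\Phi]\in H^{\dim R}_\KK(U,U\sm Z)=H^{\dim R}_\KK(Y,Y\sm Z).
\]
Suppose $R=\bigoplus_{j=1}^r{\mb C}_{k_j}$ with all summands nontrivial. Then $\Phi$ vanishes on the fixed set of $U$, and there $[\Phi]$ restricts to the Euler class
\begin{equation}\label{euler}
e(R)=k_1\cdots k_r\,\uu^r\ne0 .
\end{equation}
If instead $\Phi=(\Phi_0,\Phi')$ takes values in ${\mb R}\oplus R$, the restriction is $\Phi_0^*\tau\cup e(R)$.

\subsection{Two lemmas}

\begin{lemma}\label{extend}
Let $\alpha$ be an aspherical class on a manifold $Y$. There is a class $\hat\alpha\in H^*_{S^1}({\mc L}_0Y)$ whose restriction to the constant loops is $\alpha\otimes1\in H^*(Y)\otimes{\mb Q}[\uu]$.
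\end{lemma}

\begin{proof}
By definition $\alpha$ is a characteristic class of a principal $\Gamma$-covering $Y'\to Y$. Every lift of a contractible loop is closed. So the lifts form a principal $\Gamma$-covering of ${\mc L}_0Y$, on which $S^1$ acts commuting with $\Gamma$. Taking Borel constructions gives a principal $\Gamma$-covering of $ES^1\times_{S^1}{\mc L}_0Y$. Over $BS^1\times Y$ it is $BS^1\times Y'$. Let $\hat\alpha$ be the corresponding characteristic class.
\end{proof}

\begin{lemma}\label{vanish}
If $(Y,Y')$ is a $\KK$-pair with $H^j(Y,Y')=0$ for $j<k$, then $H^j_\KK(Y,Y')=0$ for $j<k$. If $Y$ is a $\KK$-manifold with $H^j_c(Y)=0$ for $j<k$, then $H^j_{\KK,c}(Y)=0$ for $j<k$.
\end{lemma}

\begin{proof}
Use the spectral sequence $H^a(B\KK;H^b(Y,Y'))\Rightarrow H^{a+b}_\KK(Y,Y')$. For the second statement take $Y'=Y\sm C$ and pass to the direct limit. This commutes with $H^a(B\KK;\cdot)$ because $B\KK$ has finite skeleta.
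\end{proof}

\section{Meromorphic Disks with Lagrangian Boundary Condition}\label{sec3}

In this section $L\subset{\mb C}^n$ is as in Theorem \ref{thmdisk}, and $\alpha\in H^n(L;{\mb Q})$ is an aspherical class with $\int_L\alpha\ne0$. By Gromov compactness $\hbar(L)$ is positive and is attained. By continuity it suffices to prove the theorem for $t_j=d_j/N$, where the $d_j\ge0$ are integers and $N=\sum d_j\ge1$. We fix these integers and put
\[
E=\max_{z\in L}\ \sum_jd_j\,\pi|z_j|^2 .
\]
We must show that $\hbar(L)\le E/N$.

\subsection{The linear model}

Let $W=W^{2,2}(S^1,{\mb C}^n)$, and let ${\mc B}\subset W$ be the Hilbert submanifold of contractible loops in $L$. For $D\ge0$ let $\Pi_D:W\to W_{<-D}$ be the projection to the Fourier modes $k<-D$. The zeros of $\Pi_D|_{\mc B}$ are boundary values of meromorphic disks with a pole of order at most $D$ at the origin.

\begin{lemma}\label{fredholm}
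The map $\Pi_D|_{\mc B}$ is Fredholm of index $n+2nD$, and its determinant line bundle is orientable.
\end{lemma}

\begin{proof}
This is the usual orientation argument (cf.\ \cite[Chapter 8]{FOOO}). Call an oriented orthonormal framing of $\gamma^*TL$ preferred if it extends over a disk in $L$ spanning $\gamma$. The preferred framings form a single homotopy class. For $n\ge3$ this holds because $w_2(L)$ vanishes on $\pi_2(L)$. For $n\le2$ an essential manifold has $\pi_2=0$.

Since $L$ is Lagrangian, a preferred framing is a contractible loop $U:S^1\to U(n)$. It identifies the linearization at $\gamma$ with
\[
T_U:W^{2,2}(S^1,{\mb R}^n)\to W_{<-D},\qquad \xi\mapsto\Pi_D(U\xi).
\]
The commutator of $\Pi_D$ with multiplication by $U$ is compact, since it has finite rank for trigonometric polynomials. So $T_U$ differs by a compact operator from $\Pi_DU\Pi_D\circ T_{\rm Id}$. Here $\Pi_DU\Pi_D$ is Fredholm on $W_{<-D}$, with parametrix $\Pi_DU^{-1}\Pi_D$. For constant $U$ the operator $T_U$ is onto, and its kernel is the space of real trigonometric polynomials of degree at most $D$. Hence every $T_U$ is Fredholm of index $n(2D+1)$.

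The fundamental group of ${\mc L}_0U(n)$ is generated by a circle of constant loops, along which the kernel does not move. So $\det T_U$ is orientable. The space of loops with a preferred framing fibers over ${\mc B}$ with connected fibers, so the orientation descends to ${\mc B}$.
\end{proof}

\begin{defn}\label{balanced}
A loop $\gamma=(\gamma_1,\dots,\gamma_n)\in{\mc B}$ is {\bf balanced} if
\begin{align}
\hat\gamma_j(k)&=0&&\text{for } k<-d_j,\ 1\le j\le n,\label{pole}\\
\int_0^{2\pi}|\gamma'(t)|^2e^{-ikt}dt&=0&&\text{for }1\le k\le N-1.\label{bal}
\end{align}
We denote the set of balanced loops by ${\mc Z}$. It is closed and $S^1$-invariant, and it contains the constant loops.
\end{defn}

\subsection{Compactness}

\begin{prop}\label{compact}
If $\hbar(L)>E/N$, then ${\mc Z}$ is compact.
\end{prop}

\begin{proof}
Let $\gamma^{(i)}\in{\mc Z}$ be a sequence. Write
\[
v^{(i)}(z)=\sum_k\hat\gamma^{(i)}(k)z^k=h^{(i)}(z)+q^{(i)}(z),
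\]
where $h^{(i)}$ collects the terms with $k\ge0$. Let $A=\{\frac12<|z|\le1\}$. Then $v^{(i)}$ is holomorphic on $A$ with boundary on $L$, hence smooth up to the unit circle. The $q^{(i)}$ have a bounded number of bounded coefficients, so they are uniformly bounded in $C^1(A)$. By the maximum principle the $h^{(i)}$ are uniformly bounded as well.

{\bf Step 1.} We bound the energy. A contractible loop $\gamma$ in a Lagrangian has zero symplectic action, that is, $\sum_kk|\hat\gamma(k)|^2=0$. By \eqref{pole} and Parseval's identity,
\begin{equation}\label{energy}
\int_{\mb D}|\partial_zh^{(i)}|^2=\pi\sum_{k>0}k|\hat\gamma^{(i)}(k)|^2=\pi\sum_{k<0}|k|\,|\hat\gamma^{(i)}(k)|^2\le\frac1{2\pi}\int_0^{2\pi}\sum_jd_j\pi|\gamma_j^{(i)}|^2dt\le E.
\end{equation}
We apply Theorem \ref{bubbling} to $v^{(i)}|_A$. After passing to a subsequence we get a finite set $S\subset S^1$ of bubbling points, away from which $v^{(i)}$ converges with all derivatives. At least $\hbar(L)$ of energy concentrates at each point of $S$. Since $\partial_zq^{(i)}$ is bounded on $A$, the same is true for $h^{(i)}$. Thus $\#S\cdot\hbar(L)\le E$, and so $\#S\le N-1$.

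{\bf Step 2.} We show that $I_i=\int|\partial_t\gamma^{(i)}|^2dt$ is bounded. The function
\[
\rho(t)=\prod_{s\in S}|e^{it}-e^{is}|^2
\]
is a nonnegative trigonometric polynomial of degree at most $N-1$, with mean $\rho_0>0$. By \eqref{bal} and its complex conjugate,
\[
\int_0^{2\pi}\rho\,|\partial_t\gamma^{(i)}|^2dt=\rho_0I_i .
\]
The compact set $\{\rho\ge\rho_0/2\}$ is disjoint from $S$, so $|\partial_t\gamma^{(i)}|$ is uniformly bounded on it. Therefore $\rho_0I_i\le\frac12\rho_0I_i+C$, which bounds $I_i$.

{\bf Step 3.} By Step 2 the sums $\sum k^2|\hat\gamma^{(i)}(k)|^2$ are bounded. So the integral of $|\partial_zh^{(i)}|^2$ over every circle centered at the origin is uniformly bounded, and
\[
\int_{1-r<|z|<1}|\partial_zh^{(i)}|^2\le C'r .
\]
No energy concentrates on the boundary, hence $S=\emptyset$. The subsequence $\gamma^{(i)}$ therefore converges in $C^\infty$, and its limit lies in ${\mc Z}$.
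\end{proof}

\subsection{Proof of the area bounds}

\begin{proof}[Proof of Theorem \ref{thmdisk}]
Suppose $\hbar(L)>E/N$, so that ${\mc Z}$ is compact.

At a given $\gamma\in{\mc B}$, the linearization of $\Pi_0|_{\mc B}$ has closed image of finite codimension. Finitely many Fourier modes span a complement, so the linearization of $\Pi_D|_{\mc B}$ is onto for large $D$. Surjectivity is an open condition and persists when $D$ increases. So we can fix $D\ge\max d_j$ for which it holds at all points of ${\mc Z}$.

Let ${\mc M}$ be the set of zeros of $\Pi_D|_{\mc B}$ at which the linearization is onto. By Lemma \ref{fredholm} it is an orientable manifold of dimension $n+2nD$, and it contains ${\mc Z}$. The circle acts on ${\mc M}$ continuously by diffeomorphisms, hence smoothly \cite[Chapter V]{MZ}. The fixed set is $L$, with normal bundle $\nu=\bigoplus_{k=1}^DTL\otimes_{\mb R}{\mb C}_k$. Modulo $H^{>0}(L)$ we have $e(\nu)=\pm(D!)^n\uu^{nD}$.

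The remaining equations in \eqref{pole} and \eqref{bal} define an equivariant map
\[
\Phi:{\mc M}\to R=\bigoplus_{j=1}^n\ \bigoplus_{k=d_j+1}^D{\mb C}_{-k}\ \oplus\ \bigoplus_{k=1}^{N-1}{\mb C}_k
\]
with zero set ${\mc Z}$. Here $\dim_{\mb C}R=(nD-N)+(N-1)=nD-1$. With $\hat\alpha$ from Lemma \ref{extend}, the class $\hat\alpha\cup[\Phi]$ has compact support and degree $\dim{\mc M}-2$. Its integral over ${\mc M}$ vanishes for degree reasons. Since $\alpha$ has top degree on $L$, Theorem \ref{localization} and \eqref{euler} give
\begin{equation}\label{count}
0=\int_{\mc M}\hat\alpha\cup[\Phi]=\int_L\frac{\alpha\cup e(R)}{e(\nu)}=\pm\frac{(N-1)!}{d_1!\cdots d_n!}\ \uu^{-1}\int_L\alpha .
\end{equation}
This is a contradiction.
\end{proof}

\begin{rem}
The factor in \eqref{count} is $1/N$ times the coefficient of $y_1^{d_1}\cdots y_n^{d_n}$ in the $N$-th power of the Givental--Hori--Vafa potential $y_1+\dots+y_n$ of ${\mb C}^n$. For $d_1=\dots=d_n=1$ it is $(n-1)!$, the tangency count of \cite{CM}.
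\end{rem}

\begin{proof}[Proof of Corollary \ref{cortoric}]
The lift $L$ of $\bar L$ is a principal torus bundle over $\bar L$, so it is orientable and aspherical. Theorem \ref{thmdisk} applies to it. Together with the minimax theorem, it gives
\[
\hbar(L)\le\min_t\,\max_{x\in P}\sum_jt_j\ell_j(x)=\max_{x\in P}\,\min_j\ell_j(x)=T(P).
\]
The level set $\mu^{-1}(0)$ is simply connected, being a deformation retract of the complement of linear subspaces of complex codimension at least two. So the boundary of a quasidisk also bounds a disk in $\mu^{-1}(0)$. This disk has the same area by Stokes' theorem, and so does its projection to $\bar X$.

Finally, the fiber over $x\in{\rm Int}\,P$ lifts to the product torus with areas $\ell_j(x)$. The components of its holomorphic disks are multiples of Blaschke products, so its value of $\hbar$ is $\min_j\ell_j(x)$.
\end{proof}

\section{The Width of Essential Bands}\label{sec4}

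\subsection{The class of a wide band}

We now replace meromorphic disks by a family of loops of bounded speed.

\begin{hyp}\label{hyp}
$M^n$ is connected and oriented, and $(V,g)$ is a connected essential band of width $w$ in $M$. We are given an $S^1$-space ${\mc E}$ containing $M$ as a set of fixed points, and a continuous equivariant map ${\mc E}\to{\mc L}M$, $e\mapsto\gamma_e$, with the following properties.
\begin{enumerate}
\item For $x\in M$, the loop $\gamma_x$ is constant at $x$.
\item Every $\gamma_e$ which lies in $V$ is $\sigma$-Lipschitz.
\end{enumerate}
\end{hyp}

Connectedness of $V$ is no restriction, since some component of an essential band is essential.

\begin{prop}\label{key}
Assume Hypothesis \ref{hyp}, and let $d\ge1$ be an integer with $w>\pi\sigma/d$. Then there are a compact set $C\subset V$, a closed invariant set ${\mc Z}\subset{\mc E}$ all of whose loops lie in $C$, and a class
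\[
\Xi\in H^{n+2d-2}_{S^1}({\mc E},{\mc E}\sm{\mc Z})
\]
whose restriction to $H^*_c(M)\otimes{\mb Q}[\uu]$ is $\theta\otimes\uu^{d-1}$ with $0\ne\theta\in H^n_c(M)$.
\end{prop}

\begin{proof}
Let ${\mc U}\subset{\mc E}$ be the set of $e$ such that $\gamma_e$ lies in $V$ and is contractible in $V$. It is open and invariant. Define
\[
\Phi:{\mc U}\to{\mb R}\oplus{\mb C}_1\oplus\dots\oplus{\mb C}_{d-1},\qquad\Phi(e)=\big(\widehat{g\circ\gamma_e}(k)\big)_{0\le k\le d-1},
\]
and let ${\mc Z}=\Phi^{-1}(0)$. For $e\in{\mc Z}$ the function $g\circ\gamma_e$ is $\sigma$-Lipschitz, so Theorem \ref{bohr} gives
\[
|g\circ\gamma_e|\le\frac{\pi\sigma}{2d}<\frac w2 .
\]
Thus $\gamma_e$ lies in $C=\{|g|\le\pi\sigma/2d\}$, which is compact because $g$ is proper. A uniform limit of such loops lies in $C$ and is again contractible in $V$. Hence ${\mc Z}$ is closed in ${\mc E}$.

Take $\alpha$ as in Definition \ref{defn11}, and pull back $\hat\alpha$ along ${\mc U}\to{\mc L}_0V$. Put
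\[
\Xi=\hat\alpha\cup[\Phi]\in H^*_{S^1}({\mc U},{\mc U}\sm{\mc Z})=H^*_{S^1}({\mc E},{\mc E}\sm{\mc Z}).
\]
Its degree is $(n-1)+(2d-1)$. On ${\mc U}\cap M=V$ we have $\Phi=(g,0,\dots,0)$. So $\Xi$ restricts to $\theta\otimes\uu^{d-1}$ with $\theta=(d-1)!\,\alpha\cup g^*\tau$, and $\int_M\theta\ne0$.
\end{proof}

\subsection{Normed spaces}

\begin{proof}[Proof of Theorem \ref{thmband} (2) and (3)]
Identify $M$ with ${\mb R}^n$. Let ${\mc E}={\mb R}^n\times{\mb C}^n$, with $S^1$ acting on the second factor with weight one.

For (2) we take the ellipses
\[
\gamma_{x,z}(t)=x+{\rm Re}(ze^{it}).\]
They satisfy $\gamma'(t)=\frac12\big(\gamma(t+\frac\pi2)-\gamma(t-\frac\pi2)\big)$. So Hypothesis \ref{hyp} holds with $\sigma=\frac12{\rm diam}\,V$.

For (3), let $\Delta$ be the $2\pi$-periodic function with $\Delta(t)=1-\frac2\pi|t|$ on $[-\pi,\pi]$. We take
\[
\gamma_{x,z}(t)=\big(x_j+|z_j|\,\Delta(t+\arg z_j)\big)_{1\le j\le n}.
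\]
This family is continuous and equivariant. If the loop lies in the cube then all $|z_j|\le1$. So Hypothesis \ref{hyp} holds with $\sigma=2/\pi$.

In both cases the assertion is that $w\le\pi\sigma/n$. Suppose not, and apply Proposition \ref{key} with $d=n$. The set ${\mc Z}$ is closed. It is bounded because its loops lie in $C$. So $\Xi$ defines a class in $H^{3n-2}_{S^1,c}({\mb R}^{3n})$, which is zero by Lemma \ref{vanish}. Restricting to ${\mb R}^n\times0$ gives $\theta=0$, a contradiction.
\end{proof}

\subsection{Positive sectional curvature}

Let $\Lambda=W^{1,2}(S^1,M)$ and
\[
\Lambda^a=\Big\{\gamma\in\Lambda\ \Big|\ \frac1{2\pi}\int_0^{2\pi}|\gamma'|^2dt\le a^2\Big\}.
\]

\begin{lemma}\label{reparam}
For $a,\epsilon>0$ there is a continuous equivariant map $\Lambda^a\to{\mc L}M$ which fixes the constant loops and takes values in $(a+\epsilon)$-Lipschitz loops.
\end{lemma}

\begin{proof}
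For $\gamma\in\Lambda^a$ let $m(\gamma)\le a+\epsilon$ be the mean of $|\gamma'|+\epsilon$. Define $\phi_\gamma:{\mb R}\to{\mb R}$ by
\[
\phi_\gamma'=\frac{|\gamma'|+\epsilon}{m(\gamma)},\qquad\int_0^{2\pi}(\phi_\gamma(t)-t)\,dt=0 .
\]
It induces a homeomorphism of the circle which depends continuously on $\gamma$. Moreover $\phi_{s\cdot\gamma}(t)=\phi_\gamma(t+s)-s$. Hence $\gamma\mapsto\gamma\circ\phi_\gamma^{-1}$ is continuous and equivariant, and the new loop is $m(\gamma)$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmband} (1)]
We may assume that $M$ and $V$ are connected. The universal cover of $M$ is closed by Myers' theorem. A component of the preimage of $V$ is a finite cover of $V$, hence an essential band of the same width. So we may assume that $M$ is simply connected.

Fix a large integer $k$, and let $d$ be the largest integer with
\begin{equation}\label{degree}
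n+2d-1<k(n-1).
\end{equation}
Let $\epsilon>0$. By Lemma \ref{morse} there is $a\in(\frac k2,\frac k2+\epsilon)$ with $H^j(\Lambda,\Lambda^a)=0$ for $j<k(n-1)$. By Lemma \ref{vanish} and \eqref{degree}, the restriction map
\begin{equation}\label{onto}
H^{n+2d-2}_{S^1}(\Lambda)\to H^{n+2d-2}_{S^1}(\Lambda^a)
\end{equation}
is onto.

Suppose $w>\pi(a+\epsilon)/d$. Apply Proposition \ref{key} to ${\mc E}=\Lambda^a$, with the map of Lemma \ref{reparam}. By \eqref{onto} we obtain a class $\Xi\in H^*_{S^1}(\Lambda)$ which restricts on $M$ to $\theta\otimes\uu^{d-1}$, where $0\ne\theta\in H^n(M)$. Its restriction to a point of $M$ is zero. So Theorem \ref{goodwillie} gives $\uu^r\Xi=0$ for some $r$. Restricting to $M$ gives $\theta\otimes\uu^{r+d-1}=0$, which is false.

Therefore $w\le\pi(a+\epsilon)/d$. Letting $\epsilon\to0$ gives $w\le\pi k/2d$. Finally $2d/k\to n-1$ as $k\to\infty$.
\end{proof}

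\subsection{Extremal bands}

The complement of two antipodal points in $S^2$ is an essential band of width $\pi$. The complement of two orthogonal great circles in $S^3$ is an essential band of width $\pi/2$, with cross-section $T^2$. So (1) is sharp for $n=2,3$.

For (3) we construct, for $n=2^k$, a band $(V_n,g_n)$ of width $2/n$ in $[-1,1]^n$. It will be homeomorphic to $T^{n-1}\times(-\frac1n,\frac1n)$, with $g_n$ the projection, and hence essential. Start with $V_1=(-1,1)$ and $g_1(x)=x$. Given $(V_n,g_n)$, put
\[
V_{2n}=\{(x,y)\in V_n\times V_n\ |\ (g_n(x),g_n(y))\ne(0,0)\},
\]
\[
g_{2n}(x,y)=\max\{|g_n(x)|,|g_n(y)|\}-\frac1{2n}.
\]
The function $g_{2n}$ is locally $1$-Lipschitz for the $\ell^\infty$ norm. The set $V_{2n}$ is the product of $T^{2n-2}$ with a punctured open square, which is foliated by concentric squares. So $V_{2n}\cong T^{2n-1}\times(-\frac1{2n},\frac1{2n})$, with $g_{2n}$ the projection. This completes the proof of Theorem \ref{thmband}.

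\section{Inscribed Polygons and Normal Curvature}\label{sec5}

In higher codimension it is simpler to replace loops by polygons. Let $p$ be an odd prime and $\zeta=e^{2\pi i/p}$. An {\bf affine regular $p$-gon} in ${\mb R}^n$ is a sequence
\[
P_j=x+{\rm Re}(z\zeta^j),\qquad j\in{\mb Z}/p,
\]
with $x\in{\mb R}^n$ and $z\in{\mb C}^n$. Degenerate polygons are allowed.

\begin{thm}\label{polygon}
Let $\Sigma$ be a closed aspherical Riemannian manifold of dimension $m\ge1$, with universal cover $\tilde\Sigma$. Let $f:\Sigma\to{\mb R}^n$ be continuous, and denote its lift to $\tilde\Sigma$ also by $f$. Suppose $(n-m)(p-1)<2n$. Then for every $\delta>0$ there are points $y_j\in\tilde\Sigma$, $j\in{\mb Z}/p$, such that $(f(y_j))$ is an affine regular $p$-gon and
\[
\max_j\,{\rm dist}(y_j,y_{j+1})=\delta .
\]
\end{thm}

\begin{proof}
Passing to a double cover, we may assume that $\Sigma$ is orientable. Let $\Gamma=\pi_1(\Sigma)$, and let $Y=\tilde\Sigma^p/\Gamma$ be the quotient by the diagonal action. The group $\KK={\mb Z}/p$ acts on $Y$ by cyclic shifts.

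Since $\tilde\Sigma$ is contractible, $Y$ is an orientable manifold of dimension $mp$ which is homotopy equivalent to $\Sigma$. By Poincar\'e duality, $H^j_c(Y)\cong H_{mp-j}(\Sigma)=0$ for $j<m(p-1)$. Lemma \ref{vanish} then gives
\begin{equation}\label{polyvanish}
H^j_{\KK,c}(Y)=0\qquad\text{for }j<m(p-1).
\end{equation}

The function $s(y)=\max_j{\rm dist}(y_j,y_{j+1})$ on $Y$ is invariant. It is proper because $\Sigma$ is compact. Consider the equivariant map
\[
\Phi:Y\to R=\bigoplus_{k=2}^{(p-1)/2}({\mb C}_k)^n,\qquad\Phi_k(y)=\sum_jf(y_j)\zeta^{-jk}.
\]
By Fourier inversion on ${\mb Z}/p$, it vanishes exactly when $(f(y_j))$ is an affine regular $p$-gon. The hypothesis on $p$ says that $\dim_{\mb R}R=n(p-3)<m(p-1)$.

Suppose $\Phi$ has no zero on $\{s=\delta\}$. Then its zero set in the open set $U=\{s<\delta\}$ is compact. So $[\Phi|_U]$ defines a class in $H^{n(p-3)}_{\KK,c}(Y)$, which vanishes by \eqref{polyvanish}. But its restriction to a diagonal point $(y_0,\dots,y_0)$ is $e(R)$, which is nonzero by \eqref{euler}. This is a contradiction.
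\end{proof}

\begin{lemma}\label{side}
For any norm, every side of an affine regular $p$-gon has length at most $2\sin(\pi/2p)$ times the diameter of the polygon.
\end{lemma}

\begin{proof}
For every integer $a$,
\[
P_{j+1+a}-P_{j-a}=2\sin\frac{(2a+1)\pi}p\cdot{\rm Re}\big(iz\,e^{(2j+1)\pi i/p}\big).
\]
One of the two integers $(p\pm1)/2$ is odd. Taking it as $2a+1$, the sine equals $\cos(\pi/2p)$. Comparing with $a=0$, we see that the side $P_{j+1}-P_j$ is
\[
\frac{\sin(\pi/p)}{\cos(\pi/2p)}=2\sin\frac\pi{2p}
\]
times a difference of two vertices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcurv}]
Let $f$ be the immersion, and give $\Sigma$ the induced metric. Since $\Sigma$ is closed, $\kappa>0$. Apply Theorem \ref{polygon} with $\delta=\pi/\kappa$, and choose $j$ with ${\rm dist}(y_j,y_{j+1})=\delta$.

A minimizing geodesic between these two points maps to a unit speed curve $\beta:[-\frac\delta2,\frac\delta2]\to{\mb R}^n$ with $|\beta''|\le\kappa$. The angle between $\beta'(t)$ and $\beta'(0)$ is at most $\kappa|t|$. Therefore
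\[
|f(y_{j+1})-f(y_j)|\ge\int_{-\delta/2}^{\delta/2}\langle\beta'(t),\beta'(0)\rangle\,dt\ge\int_{-\delta/2}^{\delta/2}\cos(\kappa t)\,dt=\frac2\kappa .
\]
The polygon lies in the unit ball, so Lemma \ref{side} gives $2/\kappa\le4\sin(\pi/2p)$. This is the first assertion.

If $n/c<2$ we take $p=3$. Otherwise Bertrand's postulate gives an odd prime with $n/c<p\le2n/c$. In both cases $\kappa>n/(\pi c)$. The asymptotic bound follows from the prime number theorem.
\end{proof}

\appendix

\section{Classical Results}\label{appa}

\subsection{Bubbling and localization}

The first statement is compactness modulo bubbling for holomorphic curves with Lagrangian boundary condition. See \cite[Section 4.6]{MS} and \cite{Frauenfelder}, and \cite[Section 2]{WX} for its extension to vortices.

\begin{thm}\label{bubbling}
Let $L\subset{\mb C}^n$ be a closed Lagrangian. Let $v^{(i)}:\{\frac12<|z|\le1\}\to{\mb C}^n$ be holomorphic maps sending the unit circle to $L$, with uniformly bounded images and energies. Then there are a subsequence and a finite subset $S$ of the unit circle such that $v^{(i)}$ converges with all derivatives on compact sets disjoint from $S$, and
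\[
\lim_{r\to0}\,\liminf_{i\to\infty}\int_{B_r(s)\cap{\mb D}}|\partial_zv^{(i)}|^2\ge\hbar(L)\qquad\text{for all }s\in S.
\]
\end{thm}

\begin{thm}[\cite{AB}]\label{localization}
Let $S^1$ act smoothly on an oriented manifold ${\mc M}$, with compact fixed set $F$ and normal bundle $\nu$. For $\Xi\in H^*_{S^1,c}({\mc M})$,
\[
\int_{\mc M}\Xi=\int_F\frac{\Xi|_F}{e(\nu)}\ \in\ {\mb Q}[\uu,\uu^{-1}].
\]
\end{thm}

This is usually stated for closed manifolds. To reduce to that case, take a compact invariant domain with smooth boundary which contains $F$ and the support of $\Xi$ in its interior. Then double it and extend $\Xi$ by zero.

\subsection{The Bohr--Favard inequality}

\begin{thm}[{\cite{Bohr}, \cite[Chapter 7]{DL}}]\label{bohr}
Let $f:{\mb R}/2\pi{\mb Z}\to{\mb R}$ be $\sigma$-Lipschitz, with $\hat f(k)=0$ for $|k|<d$. Then $\max|f|\le\pi\sigma/2d$.
\end{thm}

\subsection{Loop spaces}

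\begin{thm}[\cite{Goodwillie}; see also \cite{VB}]\label{goodwillie}
Let $M$ be a closed simply connected manifold. Restriction to a constant loop induces an isomorphism
\[
\uu^{-1}H^*_{S^1}({\mc L}M;{\mb Q})\cong{\mb Q}[\uu,\uu^{-1}].
\]
\end{thm}

The same holds for $\Lambda=W^{1,2}(S^1,M)$, since the inclusion $\Lambda\to{\mc L}M$ is equivariant and is a homotopy equivalence.

\begin{lemma}\label{morse}
Let $M^n$ be closed with $\sec\ge1$, and let $k\ge1$. For almost every $a>k/2$ we have $H^j(\Lambda,\Lambda^a)=0$ for $j<k(n-1)$.
\end{lemma}

\begin{proof}
A closed geodesic with energy at or above that of the boundary of $\Lambda^a$ has length $\ell\ge2\pi a>k\pi$. Parametrize it by arc length on $[0,\ell]$, and let $E_1,\dots,E_{n-1}$ be parallel orthonormal normal fields. The fields
\[
\sin(r\pi t/\ell)\,E_i(t),\qquad1\le r\le k,\quad1\le i\le n-1,
\]
vanish at both ends. On their span the index form is at most $\int|\xi'|^2-|\xi|^2$, which is negative definite. So the geodesic has index at least $k(n-1)$.

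Now use the finite-dimensional approximation by broken geodesics, as in \cite[\S16]{Milnor}. It preserves the homotopy types of sublevel sets, the critical points and their indices. By Sard's theorem almost every level is regular. Between two regular levels $a<b$ we perturb the energy to a Morse function, and the lower bound on indices persists \cite[\S22]{Milnor}. Hence $H_j(\Lambda^b,\Lambda^a)=0$ for $j<k(n-1)$. Letting $b\to\infty$ and dualizing proves the lemma.
\end{proof}

\end{document}
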